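# Three axioms suffice: the spectral characterization of manifolds without orientability or compactness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a commutative spectral triple, unital or not, which satisfies the order-one, regularity and finiteness conditions comes from an elliptic first-order operator on a smooth manifold. No orientation cycle, dimension, Dixmier trace, compact resolvent or strong regularity is assumed. This gives a reconstruction theorem for noncompact and non-orientable manifolds. It also proves Connes' reconstruction theorem under his five original conditions, without the additional hypotheses of his proof. Examples show that each of the three conditions is needed.

## 1. Introduction

Carey, Gayral, Rennie and Sukochev [CGRS] develop index theory on the premise that nonunital spectral triples model locally compact spaces. They show that manifolds of bounded geometry give such triples. We address the converse: when does a commutative spectral triple come from a manifold?

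### Previous results

For a unital commutative triple $(\mathcal A,H,D)$ and an integer $p\ge1$, Connes [C1] proposed the following conditions, stated here as in [C2, §2]. Put $H_\infty=\bigcap_k\operatorname{Dom}D^k$.

1. *Dimension.* The $k$-th singular value of the resolvent of $D$ is $O(k^{-1/p})$.
2. *Order one.* $[[D,a],b]=0$ for $a,b\in\mathcal A$.
3. *Regularity.* $a$ and $[D,a]$ lie in the domain of every power of $[|D|,\cdot\,]$.
4. *Orientability.* There is a Hochschild $p$-cycle $\sum a_0\otimes\dots\otimes a_p$ such that $\sum a_0[D,a_1]\cdots[D,a_p]$ is $1$ ($p$ odd) or a grading ($p$ even).
5. *Finiteness and absolute continuity.* $H_\infty\cong e\mathcal A^k$ for a projection $e\in M_k(\mathcal A)$, and the induced Hermitian structure satisfies $\langle\xi,a\eta\rangle=\operatorname{Tr}_\omega(a(\xi|\eta)|D|^{-p})$.

Connes' reconstruction theorem [C2, Theorems 1.1 and 1.2] says that $\mathcal A=C^\infty(X)$ for a compact oriented manifold $X$, under two further hypotheses:

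- the cycle is antisymmetric;
- either all $\mathcal A$-endomorphisms of $H_\infty$ are regular (*strong regularity*), or $\mathcal A''$ has the multiplicity of the spinor representation.

Ćaćić [Ca] weakened condition 4, keeping an antisymmetric cycle and strong regularity. The survey [GB, §5.4] considered it unlikely that the original conditions suffice.

Nonunital axioms were proposed in [Re, GGISV], and noncompact reconstruction is raised as a problem in [RV, §1]. The reconstruction arguments preceding [C2] were incomplete; see the introductions of [RV, C2]. I know of no previous complete proof for noncompact or non-orientable manifolds.

### Results

A *commutative triple* $(\mathcal A,H,D)$ consists of a self-adjoint operator $D$ on a Hilbert space $H$ and a nondegenerate commutative $*$-algebra $\mathcal A\subset B(H)$, whose elements preserve $\operatorname{Dom}D$ and have bounded commutators with $D$. The norm closure of $\mathcal A$ is $C_0(X)$. We assume that $X$ is $\sigma$-compact, which is automatic if $\mathcal A$ is unital or separable. Nothing is assumed about the resolvent of $D$. Inner products are linear in the second variable.

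Our hypotheses are the following.

**(O)** The order-one condition 2.

**(R)** The regularity condition 3.

**(F)** *Local finiteness.* There is a positive Radon measure $\mu$ on $X$ such that for all $\xi,\eta\in H_\infty$,
$$\langle\xi,a\eta\rangle=\int a\,(\xi|\eta)\,d\mu\qquad(a\in C_0(X))$$
with a continuous integrable function $(\xi|\eta)$. For each $x\in X$ there are $b\in\mathcal A$ with $b(x)\ne0$ and $\xi_1,\dots,\xi_k\in H_\infty$ such that
$$(\xi_j|\eta)\in\mathcal A,\qquad b\eta=\sum_j(\xi_j|\eta)\,\xi_j\qquad\text{for all }\eta\in H_\infty.\tag{1.1}$$

Condition 5 implies (F): take $b=1$ and let the $\xi_j$ be the columns of $e$. In (F), however, the measure is arbitrary. The triples of [CGRS, §5.1] satisfy all three hypotheses.

Manifolds are Hausdorff, second countable and without boundary. Their components may have different dimensions.

**Theorem A.** *Let $(\mathcal A,H,D)$ be a commutative triple satisfying (O), (R) and (F). Then $X$ has a unique structure of smooth manifold for which*
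$$C_c^\infty(X)\subset\mathcal A\subset C^\infty(X).$$
*The measure $\mu$ is a smooth positive density. There is a smooth Hermitian bundle $E$ with $H=L^2(X,\mu;E)$ and $C_c^\infty(X,E)\subset H_\infty\subset C^\infty(X,E)$. The operator $D$ is a self-adjoint extension of an elliptic first-order differential operator. Its symbol makes each $E_x$ an orthogonal sum of Clifford modules for Euclidean metrics on $T_x^*X$.*

**Corollary B.** *Conditions 1–5 alone imply that $\mathcal A=C^\infty(X)$ for a compact oriented $p$-manifold $X$.*

The next result characterizes arbitrary Riemannian manifolds. Put $\mathcal A_c=\mathcal A\cap C_c(X)$.

**Corollary C.** *Under (O), (R) and (F), the following are equivalent:*

1. *all compactly supported $\mathcal A$-endomorphisms of $H_\infty$ are regular;*
2. *$[D,a]^2\in\mathcal A''$ for all real $a\in\mathcal A_c$;*
3. *$D$ is of Dirac type for a unique Riemannian metric, that is, $[D,a]^2=-|da|^2$ for all real $a\in\mathcal A_c$.*

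*Conversely, let $D$ be any self-adjoint extension of a symmetric Dirac-type operator on a Hermitian bundle $E$ of positive rank over any Riemannian manifold $X$. Then $(C_c^\infty(X),L^2(X,E),D)$ satisfies all these conditions.*

Summability becomes a conclusion.

**Corollary D.** *In Theorem A, suppose that $X$ has pure dimension $n\ge1$. Then $(\mathcal A_c,H,D)$ is a smoothly summable spectral triple of spectral dimension $n$ in the sense of [CGRS].*

### Method

In [C2] the orientation cycle supplies the coordinates, and local injectivity comes from Voiculescu's obstruction. Here we choose coordinates $F=(f_1,\dots,f_m)$ at a point $x$ by linear algebra in the fibre $E_x$. Regularity gives unitary flows that translate $F$. They need not preserve $\mathcal A$.

We move a delta section at $x$ by these flows and average. The main estimate shows that the average is continuous up to a very small error. This forces $x$ to be an isolated atom of the measure induced on its level set. The flows then show that nearby level sets are single points.

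The use of flows and of conjugation by $e^{i\lambda a}$ is inspired by [C2]. The smooth functional calculus is from [Re, RV], and sums of Clifford modules appear in [RV]. Lemma 2.2 is a form of Nelson's commutator theorem. Lemma 4.1(a) is the usual finite propagation argument, and Lemma 4.2 uses Malliavin's criterion for smoothness of a density.

Conditions (O), (R) and (F) are assumed in Sections 3–6.

## 2. Operator calculus

Let $\Lambda=(1+D^2)^{1/2}$. For $t\in\mathbb R$, let $H_t$ be the completion of $H_\infty$ for $\|\xi\|_t=\|\Lambda^t\xi\|$. These norms are log-convex in $t$.

Put $\delta=[\Lambda,\cdot\,]$. Let $\mathrm{OP}^r$ consist of the operators $T$ on $H_\infty$ for which every $\delta^k(T)\Lambda^{-r}$ is bounded. We use the following standard facts ([CM, Appendix B], [CGRS, §§2.3–2.4]).

- $\mathrm{OP}^0$ is the algebra of regular operators, and $D\in\mathrm{OP}^1$.
- Each $T\in\mathrm{OP}^r$ is bounded $H_{t+r}\to H_t$ for all $t$, and has a formal adjoint in $\mathrm{OP}^r$.
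- $\mathrm{OP}^r\,\mathrm{OP}^{r'}\subset\mathrm{OP}^{r+r'}$ and $[\Lambda^t,\mathrm{OP}^r]\subset\mathrm{OP}^{r+t-1}$.
- If all $\operatorname{ad}_{D^2}^k(T)\Lambda^{-k}$ and $\Lambda^{-k}\operatorname{ad}_{D^2}^k(T)$ are bounded, then $T\in\mathrm{OP}^0$.

Write $\mathrm{OP}^\infty=\bigcup_r\mathrm{OP}^r$ and $\mathrm{OP}^{r+}=\bigcap_{\varepsilon>0}\mathrm{OP}^{r+\varepsilon}$.

Let $Z$ be a tuple of commuting self-adjoint elements of $\mathrm{OP}^0$. Duhamel's formula gives $\|\delta^l(e^{i\lambda\cdot Z})\|\le C_l(1+|\lambda|)^l$. Hence, for integers $n\ge0$,
$$\|e^{i\lambda\cdot Z}\xi\|_n\le C_n\sum_{l=0}^n(1+|\lambda|)^l\|\xi\|_{n-l}.\tag{2.1}$$
By Fourier inversion, $\phi(Z)\in\mathrm{OP}^0$ for smooth $\phi$. Using duality as well, we get for $\phi\in C_c^\infty$, $n\in\mathbb Z$ and $0<h\le1$,
$$\|\phi(Z/h)\|_{H_n\to H_n}=O(h^{-|n|}).\tag{2.2}$$

Let $1_j$ be the spectral projection of $\Lambda$ for $[2^j,2^{j+1})$, $j\ge0$.

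**Lemma 2.1.**

(a) *If $T\in\mathrm{OP}^\infty$ and $\|T1_j\|=O(2^{jr})$, then $T\in\mathrm{OP}^{r+}$.*

(b) *Let $a=a^*\in\mathrm{OP}^0$ and $S\in\mathrm{OP}^r$ with $r\ge0$. Suppose that $\operatorname{ad}_a^NS=0$ for some $N$. Then $\operatorname{ad}_a^kS\in\mathrm{OP}^{(r-k)+}$ for all $k$, and $\operatorname{ad}_a^kS=0$ for $k>r$.*

*Proof.* (a) Say $T\in\mathrm{OP}^R$. The function $t\mapsto e^{it\Lambda}T1_je^{-it\Lambda}$ is $O(2^{jr})$, and its $n$-th derivative is $O(2^{jR})$, uniformly in $t$. The Landau–Kolmogorov inequality gives
$$\|\delta^k(T)1_j\|\le C_{k,n}2^{j(r+(R-r)k/n)}\qquad(k\le n).$$
Take $n$ large and sum over $j$. This shows that $\delta^k(T)\Lambda^{-r-\varepsilon}$ is bounded for every $\varepsilon>0$.

(b) Let $L\ge2^j$. By (2.1) and log-convexity, the polynomial
$$\lambda\mapsto e^{-i\lambda a}Se^{i\lambda a}1_j=\sum_{k<N}\frac{(-i\lambda)^k}{k!}\operatorname{ad}_a^k(S)1_j$$
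has norm at most $CL^r$ on $[-L,L]$. Therefore $\|\operatorname{ad}_a^k(S)1_j\|\le C'L^{r-k}$. Take $L=2^j$ and apply (a). If $k>r$, let $L\to\infty$. ∎

**Lemma 2.2.** *A skew-symmetric $Y\in\mathrm{OP}^1$ generates a unitary group $e^{sY}$ which is strongly continuous on every $H_t$, with norm at most $e^{C_t|s|}$. For $\xi\in H_t$, the derivative of $e^{sY}\xi$ in $H_{t-1}$ is $Ye^{sY}\xi=e^{sY}Y\xi$.*

*Proof.* Put $J_\varepsilon=(1+\varepsilon\Lambda)^{-1}$ and $Y_\varepsilon=J_\varepsilon YJ_\varepsilon$. This operator is bounded on each $H_t$, and
$$|2\operatorname{Re}\langle\xi,\Lambda^{2t}Y_\varepsilon\xi\rangle|=|\langle J_\varepsilon\xi,[\Lambda^{2t},Y]J_\varepsilon\xi\rangle|\le2C_t\|\xi\|_t^2.$$
So $e^{sY_\varepsilon}$ obeys the stated bound uniformly in $\varepsilon$. Also $\|Y_\varepsilon-Y\|_{H_{t+2}\to H_t}=O(\varepsilon)$. By Duhamel's formula and density, $e^{sY_\varepsilon}$ converges strongly on each $H_t$, locally uniformly in $s$. The differential equations pass to the limit in integrated form. ∎

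## 3. The bundle and a commutator lemma

Since $C_0(X)$ acts faithfully, $\mu$ has full support. Thus $(\xi|\eta)$ is unique, and each $(\cdot|\cdot)(y)$ is a positive semidefinite Hermitian form. Let $E_y$ be the quotient of $H_\infty$ by its null space, and let $\xi(y)$ be the class of $\xi$. Faithfulness also shows that $E_y\neq0$ on a dense set.

**Lemma 3.1.**

(a) *$\mathcal A_c=\{f\in C_c(X):fH_\infty\subset H_\infty\}$. This algebra contains cutoff functions, and partitions of unity over compact sets.*

(b) *The $E_y$ form a continuous Hermitian bundle $E$ of finite positive rank, and $H=L^2(X,\mu;E)$. It has local orthonormal frames consisting of compactly supported elements of $H_\infty$. Moreover $\chi\,(\xi|\eta)\in\mathcal A_c$ for $\chi\in\mathcal A_c$ and $\xi,\eta\in H_\infty$.*

(c) *For each relatively compact open $V$ there is an integer $K\ge0$ such that $\sup_V|\xi|\le C\|\xi\|_K$. In particular, elements of $H_K$ are continuous on $V$.*

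*Proof.* (a) Call the right-hand side $\mathcal M$. Approximate a Urysohn function within $1/4$ by a real $a\in\mathcal A$. Compose $a$ with a smooth $[0,1]$-valued function that is $0$ below $1/3$ and $1$ above $2/3$. This gives cutoffs in $\mathcal M$. The products $\chi_1,(1-\chi_1)\chi_2,\dots$ give partitions of unity.

With the data of (1.1), put $\kappa=\sum_j(\xi_j|\xi_j)$. Then
$$b(\eta|\eta)=\sum_j|(\xi_j|\eta)|^2\le\kappa(\eta|\eta).$$
So $|b|\le\kappa$ on a dense set, and $\kappa(x)>0$. For $f\in\mathcal M$ we have $f\kappa=\sum_j(\xi_j|f\xi_j)\in\mathcal A$. If $f$ is supported in $\{\kappa>0\}$, then $f/\kappa\in\mathcal M$ by the functional calculus, so $f\in\mathcal A$. A partition of unity gives $\mathcal M\subset\mathcal A_c$. The other inclusion follows from (R).

(b) On $\{b\ne0\}$ the $\xi_j(y)$ span $E_y$, and their Gram matrix satisfies $\Gamma^2=b\Gamma$. So $\dim E_y=\kappa(y)/b(y)$ is locally constant and positive. If $\chi\in\mathcal A_c$ is supported in this set, then
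$$\chi(\xi|\eta)=(\chi/b)\sum_j(\xi|\xi_j)(\xi_j|\eta)\in\mathcal A_c.$$
A partition of unity handles general $\chi$. The Gram–Schmidt process, with cutoffs and the functional calculus, now gives the frames. The map $\xi\mapsto(\xi(y))_y$ is an isometry with dense range in $L^2(X,\mu;E)$.

(c) For compactly supported $\zeta\in H_\infty$, the map $\xi\mapsto(\zeta|\xi)$ from $H_\infty$ to $C_0(X)$ has closed graph, because it is continuous into $L^1(\mu)$. Hence it is continuous. Apply this to finitely many frames covering $\overline V$. ∎

An *endomorphism* is an operator on $H_\infty$ commuting with $\mathcal A_c$. In local frames it is a continuous matrix function $T(y)$. So it is bounded on $H$ if it has compact support.

We need two observations about an operator $Q$ on $H_\infty$.

**Locality.** If $\operatorname{ad}_a^NQ=0$ for all $a\in\mathcal A_c$, then $Q$ does not increase supports. Indeed, if $\xi$ vanishes near $y$, choose $\chi,a\in\mathcal A_c$ with $\chi\xi=0$, $a\chi=a$ and $a(y)=1$. Then $aQ\xi=a\operatorname{ad}_\chi^N(Q)\xi=0$.

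**Vanishing symbol.** If every $[Q,a]$, $a\in\mathcal A_c$, is an endomorphism vanishing at $x$, then $(Q\xi)(x)$ depends only on $\xi(x)$. Indeed, near $x$ we have $\xi=\sum a_j\zeta_j$ in a frame, with $a_j=(\zeta_j|\xi)\in\mathcal A_c$. Hence $(Q\xi)(x)=\sum a_j(x)(Q\zeta_j)(x)$.

For real $a,b\in\mathcal A_c$ put
$$c(a)=[D,a],\qquad g(a,b)=-\tfrac12\big(c(a)c(b)+c(b)c(a)\big),\qquad P_a=[D^2,a].$$
The operators $c(a)\in\mathrm{OP}^0$ and $P_a\in\mathrm{OP}^1$ are skew-symmetric and supported in $\operatorname{supp}a$. By (O), $[P_a,b]=-2g(a,b)$.

Define three spaces of operators.

- $\mathcal B$ is the $*$-algebra of bounded endomorphisms in $\mathrm{OP}^\infty$. By Lemma 2.1(a), $\mathcal B\subset\mathrm{OP}^{0+}$.
- $\mathcal Z$ consists of the compactly supported elements of $\mathrm{OP}^0$ in the centre of $\mathcal B$. It contains $\mathcal A_c$ and is stable under smooth functions vanishing at $0$.
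- $\mathcal W=\{Q\in\mathrm{OP}^{1+}:[Q,a]\in\mathcal B\text{ for all }a\in\mathcal A_c\}$. It is a $\mathcal B$-bimodule containing $\mathcal B$, $D$ and all $P_a$.

The following lemma replaces strong regularity.

**Lemma 3.2.** *Let $a,b\in\mathcal A_c$ be real and $Z,Z'\in\mathcal Z$. Then*
$$g(a,b)\in\mathcal Z,\qquad[Z,\mathcal W]\subset\mathcal B,\qquad[ZP_aZ',\mathcal W]\subset\mathcal W.$$

*Proof.* Let $T\in\mathcal B$. Then $S=[D^2,T]\in\mathrm{OP}^{3/2}$, with $\operatorname{ad}_a^2S=-2[g(a,a),T]$ and $\operatorname{ad}_a^3S=0$. By Lemma 2.1(b), $[g(a,a),T]=0$. Polarization gives the first claim.

Let $Q\in\mathcal W$. We have
$$[[Z,Q],b]=[Z,[Q,b]]=0,\qquad[[P_a,T],b]=-2[g(a,b),T]=0.$$
So $[Z,Q]$ and $[P_a,T]$ are compactly supported endomorphisms in $\mathrm{OP}^\infty$, and hence lie in $\mathcal B$. Consequently
$$[[P_a,Q],b]=-2[g(a,b),Q]+[P_a,[Q,b]]\in\mathcal B.$$

To bound the order of $[P_a,Q]$, use the Jacobi identity:
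$$[P_a,Q]=[D^2,[a,Q]]-[a,[D^2,Q]].$$
The first term is in $\mathrm{OP}^{1+}$, since $[a,Q]\in\mathrm{OP}^{0+}$. The operator $[D^2,Q]\in\mathrm{OP}^{2+}$ is killed by $\operatorname{ad}_a^4$. So the second term is in $\mathrm{OP}^{1+}$ by Lemma 2.1(b). Thus $[P_a,Q]\in\mathcal W$, and the Leibniz rule finishes the proof. ∎

## 4. Coordinates, flows and slices

Fix $x\in X$. The values $Z(x)$, $Z\in\mathcal Z$, form a unital commutative $*$-subalgebra of $\operatorname{End}E_x$. Choose any minimal projection $\pi$ of it, and put $E'=\pi E_x$ and $d=\dim E'$.

The identity $g(a,b)(x)\pi=\beta(a,b)\pi$ defines a positive semidefinite form $\beta$ on the real elements of $\mathcal A_c$. Its null space is the kernel of $a\mapsto c(a)(x)\pi$, so it has finite rank $m$. Choose $\beta$-orthonormal $f_1,\dots,f_m$. Then
$$c(a)(x)\pi=\sum_j\beta(f_j,a)\,c(f_j)(x)\pi.\tag{4.1}$$
Put $F=(f_1,\dots,f_m)$. By subtracting multiples of a cutoff equal to $1$ near $x$, we arrange that $F(x)=0$. The case $m=0$ is allowed; then $\mathbb R^m$ is a point of mass one.

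Take a self-adjoint $Z\in\mathcal Z$ with $Z(x)=\pi$. Put $\Pi=\phi(Z)$, where $\phi$ is real and smooth, $0$ near $0$ and $1$ near $1$. For $y$ near $x$, $\Pi(y)$ is a projection of rank $d$. On its range, the joint spectrum of the commuting matrices $g(f_j,f_k)(y)$ is close to $(\delta_{jk})$.

Apply the functional calculus to a cutoff of the matrix inverse function. This gives self-adjoint $g^{jk}\in\mathcal Z$ and a relatively compact open neighbourhood $V$ of $x$ on which
$$\Pi^2=\Pi,\qquad\sum_kg^{jk}g(f_k,f_l)\,\Pi=\delta_{jl}\Pi.$$
Shrink $V$ so that $\Pi E$ has an orthonormal frame $\zeta_1,\dots,\zeta_d\in H_\infty$ over $V$. Fix $K$ as in Lemma 3.1(c).

Define
$$Y_j=\tfrac14\sum_k\Pi\big(g^{jk}P_{f_k}+P_{f_k}g^{jk}\big)\Pi,\qquad U(s)=e^{s_1Y_1}\cdots e^{s_mY_m}.$$
Each $Y_j$ is skew-symmetric and lies in $\mathrm{OP}^1\cap\mathcal W$. By Lemma 3.2, $[Y_j,\mathcal W]\subset\mathcal W$. For real $a\in\mathcal A_c$ we have $[a,Y_j]=\sum_k\Pi^2g^{jk}g(f_k,a)$. Hence
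$$[a,Y_j](x)=\beta(f_j,a)\pi,\tag{4.2}$$
and, on sections supported in $V$,
$$[\Pi,Y_j]=0,\qquad[f_k,Y_j]=\delta_{jk}\Pi.\tag{4.3}$$

For $e\in E'$, define $\ell_e\in H_{-K}$ by $\langle\ell_e,\xi\rangle=\langle e,\xi(x)\rangle$.

**Lemma 4.1.**

(a) *Each neighbourhood $W$ of $x$ contains an open neighbourhood $W'$ of $x$ such that, for all small $s$, the operators $U(s)^{\pm1}$ map elements of $H_\infty$ supported in $W'$ to elements compactly supported in $W$.*

*Let $V_1$ be the set $W'$ obtained for $W=V$. Let $\mathcal S$ be the space of $\xi\in H_\infty$ with compact support in $V_1$ and $\Pi\xi=\xi$. For all small $s$ and all smooth $\phi$:*

(b) *If $\xi\in\mathcal S$, then $\Pi U(s)^{\pm1}\xi=U(s)^{\pm1}\xi$ and $\phi(F)U(s)^{\pm1}\xi=U(s)^{\pm1}\phi(F\pm s)\xi$.*

(c) *$\phi(F)U(s)\ell_e=\phi(s)U(s)\ell_e$.*

*Proof.* (a) Let $\chi$ be a cutoff supported in $W$ and equal to $1$ near $x$. Let $C=\max_j\|[Y_j,\chi]\|$. For $\lambda>0$, the vector $\eta(t)=e^{-\lambda\chi}e^{tY_j}\xi$ solves $\eta'=(Y_j+\lambda[Y_j,\chi])\eta$. If $\xi$ is supported in $\{\chi\ge\tau\}$, it follows that
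$$\|\eta(t)\|\le e^{\lambda(C|t|-\tau)}\|\xi\|.$$
Letting $\lambda\to\infty$ shows that $e^{tY_j}\xi$ is supported in $\{\chi\ge\tau-C|t|\}$. Take $W'=\{\chi>1/2\}$ and $C\sum|s_j|<1/4$.

(b) The proof of (a) keeps all intermediate supports in $V$. As long as $e^{tY_j}\eta$ stays supported in $V$, (4.3) gives
$$\frac d{dt}e^{-tY_j}\Pi e^{tY_j}\eta=0,\qquad\frac d{dt}e^{-tY_j}f_ke^{tY_j}\eta=\delta_{jk}\Pi\eta.$$
Applying this to each factor proves (b) for coordinate functions $\phi$. The result follows for polynomials, and then for all $\phi$ by uniform approximation.

(c) For a cutoff $\chi$ supported in $V_1$ with $\chi(x)=1$, we have $\ell_e=\chi\Pi\ell_e$. So $\ell_e$ lies in the $H_{-K}$-closure of $\mathcal S$. Apply (b) and use $\phi(F+s)\ell_e=\phi(s)\ell_e$. ∎

**Lemma 4.2.** *There are positive Radon measures $\mu_s$ on $V_1$, supported in $F^{-1}(s)$, such that*
$$\int\phi(F)\,a\,d\mu=\int_{\mathbb R^m}\phi(s)\,\mu_s(a)\,ds\qquad(a\in C_c(V_1),\ \phi\in C(\mathbb R^m)).\tag{4.4}$$
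*The function $s\mapsto\mu_s(a)$ is continuous, and it is smooth if also $a\in\mathcal A_c$. If $s$ is small and $\xi$, $\eta$, $U(s)^{-1}\xi$, $U(s)^{-1}\eta$ all lie in $\mathcal S$, then*
$$\mu_s\big((\xi|\eta)\big)=\mu_0\big((U(s)^{-1}\xi\,|\,U(s)^{-1}\eta)\big).\tag{4.5}$$

*Proof.* For $\xi,\eta\in\mathcal S$, let $\nu$ be the compactly supported measure $F_*((\xi|\eta)\mu)$. By Lemma 4.1(b),
$$\int\phi(t-s)\,d\nu(t)=\langle U(s)^{-1}\xi,\phi(F)U(s)^{-1}\eta\rangle.\tag{4.6}$$
The vectors $U(s)^{-1}\xi$ and $U(s)^{-1}\eta$ are smooth in $s$. Differentiating at $s=0$ gives $|\int\partial^\alpha\phi\,d\nu|\le C_\alpha\|\phi\|_\infty$ for all $\alpha$. So $\hat\nu$ decreases rapidly, and $\nu$ has a smooth density.

Every $a\in\mathcal A_c$ supported in $V_1$ equals $(\chi\zeta_1|a\zeta_1)$ for a cutoff $\chi$ supported in $V_1$. Define $\mu_s(a)$ as the density of $F_*(a\mu)$ at $s$. This functional is positive, and $|\mu_s(a)|\le\|a\|_\infty\mu_s(\chi)$. Uniform approximation extends it to $C_c(V_1)$, preserving (4.4) and continuity in $s$. The support statement follows from (4.4), and (4.5) follows from (4.6). ∎

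## 5. The main estimate

**Proposition 5.1.** *For each $e\in E'$ there is a continuous section $v$ of $E$ over $V_1\cap F^{-1}(0)$ such that*
$$\langle e,\xi(x)\rangle=\int(v|\xi)\,d\mu_0\qquad(\xi\in\mathcal S).$$

*Proof.*

**Step 1: an equation for the delta sections.** Put $Q=D\Pi+\sum_jc(f_j)Y_j$. By (4.1) and (4.2), $[Q,a](x)=0$ for all $a\in\mathcal A_c$. By locality and the vanishing symbol observation, $(Q\xi)(x)=(Q\Pi\xi)(x)$ depends only on $\pi\xi(x)$.

Hence the adjoint $Q^*=\Pi D+\sum_jY_jc(f_j)$ preserves the $d$-dimensional space $L=\{\ell_e:e\in E'\}$. Each $c(f_j)$ also preserves $L$, and $\Pi D=D-[D,\Pi]$ on $L$. By Lemma 3.2, $[D,\Pi]\in\mathcal B$. Writing a basis of $L$ as a column $\boldsymbol\ell$, we obtain
$$D\boldsymbol\ell=\sum_jM_jY_j\boldsymbol\ell+N\boldsymbol\ell,\qquad M_j\in M_d(\mathbb C),\quad N\in M_d(\mathcal B).\tag{5.1}$$

**Step 2: transport.** Put $w(s)=U(s)\boldsymbol\ell$ and $T^s=U(s)TU(s)^{-1}$. Then $\partial_jw=Y_j^{s(j)}w$, where $s(j)=(s_1,\dots,s_{j-1},0,\dots,0)$. Applying $U(s)$ to (5.1) gives
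$$(D+i)w=\sum_jM_j\partial_jw+(N+i)w+S(s)w,\tag{5.2}$$
where
$$S(s)=(D-D^s)+(N^s-N)+\sum_jM_j\big(Y_j^s-Y_j^{s(j)}\big).$$

For $T\in\mathcal W$, every $\operatorname{ad}_{Y_j}^kT$ lies in $\mathcal W\subset\mathrm{OP}^2$. Taylor's formula and Lemma 2.2 therefore give, for each $n\ge1$,
$$e^{tY_j}Te^{-tY_j}=\sum_{k<n}\frac{t^k}{k!}\operatorname{ad}_{Y_j}^kT+O(|t|^n)$$
in the norm of operators $H_{-K}\to H_{-K-2}$. Apply this to the innermost conjugation in $T^s$, then to the next conjugation of each coefficient, and so on. The remainders are only conjugated further, which preserves their size. Since $S(0)=0$, we get
$$S(s)=\sum_{0<|\alpha|<n}s^\alpha S_\alpha+O(|s|^n),\qquad S_\alpha\in M_d(\mathrm{OP}^{1+}),\tag{5.3}$$
in the same norm.

**Step 3: averaging.** For $\psi\in C_c^\infty(\mathbb R^m)$ and $0<h\le1$, put
$$I_h(\psi)=\int\psi(s/h)\,w(s)\,ds.$$
This is bounded in $H_{-K}$ uniformly in $h$. Let $G=(D+i)^{-1}$. Integrating by parts in (5.2) and using (5.3) gives
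$$I_h(\psi)=-h^{-1}\sum_jGM_jI_h(\partial_j\psi)+G(N+i)I_h(\psi)+\sum_{0<|\alpha|<n}h^{|\alpha|}GS_\alpha I_h(s^\alpha\psi)+O(h^n),\tag{5.4}$$
with the error measured in $H_{-K-1}$.

Set $q=2K+2$ and $\varepsilon=1/(q+n)$. Apart from the error, each term on the right is some $I_h(\psi')$ preceded by a factor of one of two kinds:

- a factor of norm $O(h^{-1})$ from $H_t$ to $H_{t+1-\varepsilon}$, for every $t$;
- a factor of norm $O(h)$ from $H_t$ to $H_{t-\varepsilon}$, for every $t$.

Substitute (5.4) into itself repeatedly. Stop expanding a term when it has $q$ factors of the first kind or $n$ factors of the second. This produces finitely many terms. Each has fewer than $q+n$ factors, so its $\varepsilon$-losses total at most one derivative.

Terms with $q$ factors of the first kind are $O(h^{-q})$ in $H_{-K+q-1}=H_{K+1}$. All other terms, including the errors, are $O(h^{n-q})$ in $H_{-K-2}$.

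Choose $\varphi\in C_c^\infty(\{|s|<1\})$ equal to $1$ on $\{|s|\le1/2\}$. Put $h_j=2^{-j}$ and
$$u_j=\int\varphi(s/h_j)\,U(s)\ell_e\,ds.$$
We have shown that
$$u_j=v_j+z_j,\qquad\|v_j\|_{K+1}=O(h_j^{-q}),\qquad\|z_j\|_{-K-2}=O(h_j^{n-q}).\tag{5.5}$$
The exponent $q$ does not depend on $n$. We now fix $n=(2K+3)(q+K+m+3)$.

**Step 4: convergence on the level set.** For large $j$, Lemma 4.1(c) gives $u_{j+1}=\varphi(F/h_{j+1})u_j$. Hence
$$\Delta_j:=v_{j+1}-\varphi(F/h_{j+1})v_j=\varphi(F/h_{j+1})z_j-z_{j+1}.$$
By (2.2) and (5.5), the two expressions give
$$\|\Delta_j\|_{K+1}=O(h_j^{-q-K-1}),\qquad\|\Delta_j\|_{-K-2}=O(h_j^{n-q-K-2}).$$
By log-convexity,
$$\|\Delta_j\|_K=O\big(h_j^{\,n/(2K+3)-q-K-2}\big)=O(h_j).$$
The $v_j$ are continuous on $V$. Lemma 3.1(c) and summation give, for $l>j$,
$$|v_l-v_j|\le Ch_j\quad\text{on }V\cap\{|F|\le h_l/2\}.\tag{5.6}$$
So $v_j$ converges uniformly on $V\cap F^{-1}(0)$ to a continuous section $v$.

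**Step 5: identification of the limit.** Let $\rho\ge0$ be smooth, of integral one and supported in $\{|s|<1/2\}$. Put $\rho_l(s)=h_l^{-m}\rho(s/h_l)$, and let $\xi\in\mathcal S$. By Lemma 4.1(c), as $l\to\infty$,
$$\langle u_l,\rho_l(F)\xi\rangle=\int\rho_l(s)\langle U(s)\ell_e,\xi\rangle\,ds\longrightarrow\langle e,\xi(x)\rangle.$$
For fixed $j$, write $u_l=v_j+(v_l-v_j)+z_l$ in the left-hand side.

- The contribution of $v_j$ tends to $\mu_0((v_j|\xi))$, by Lemma 4.2.
- The contribution of $v_l-v_j$ is at most $Ch_j\int\rho_l(s)\mu_s(|\xi|)\,ds=O(h_j)$, by (5.6).
- The contribution of $z_l$ is $O(h_l^{n-q-m-K-2})$, by (2.2), and tends to zero.

Thus $\langle e,\xi(x)\rangle=\mu_0((v_j|\xi))+O(h_j)$. Let $j\to\infty$. ∎

## 6. Proof of Theorem A

**The central slice is a point.** Take a unit vector $e\in E'$ and $\zeta\in\mathcal S$ with $\zeta(x)=e$. Apply Proposition 5.1 to $\xi=a\zeta$, $a\in\mathcal A_c$. This shows that $(v|\zeta)\mu_0$ is the Dirac mass $\delta_x$. So the continuous function $(v|\zeta)$ is nonzero at $x$, and hence near $x$ in $F^{-1}(0)$. Therefore $x$ has an open neighbourhood $V_2\subset V_1$ with
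$$\mu_0|_{V_2}=\mu_0(\{x\})\,\delta_x,\qquad\mu_0(\{x\})>0.$$

**Nearby slices are points.** Let $V_3$ be given by Lemma 4.1(a) for $W=V_2$. For small $s$ and $\xi,\eta\in\mathcal S$ supported in $V_3$, (4.5) gives
$$\mu_s\big((\xi|\eta)\big)=\mu_0(\{x\})\,\big\langle(U(s)^{-1}\xi)(x),(U(s)^{-1}\eta)(x)\big\rangle.$$
The vectors on the right lie in $E'$, so this Hermitian form has rank at most $d$.

Suppose that the support of $\mu_s$ contained two points of $V_3$. Take cutoffs $\chi_1,\chi_2$ at these points, with disjoint supports in $V_3$. The $2d$ sections $\chi_k\zeta_j$ would be pairwise orthogonal and non-null for the form, which is impossible. So $\mu_s|_{V_3}$ is zero or a point mass.

**The chart.** Fix a cutoff $\chi$ supported in $V_3$ with $\chi(x)=1$. For $s$ in a small open ball $B$ about $0$ we have $\mu_s(\chi)>0$. Hence
$$\mu_s|_{V_3}=J(s)\,\delta_{y(s)},\qquad J(s)>0,\qquad F(y(s))=s.$$
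For every $a\in\mathcal A$, the function
$$a(y(s))=\frac{\mu_s(\chi a)}{\mu_s(\chi)}$$
is smooth on $B$ by Lemma 4.2. Since $\mathcal A$ is dense in $C_0(X)$, the map $y$ is continuous. Also $J(s)=\mu_s(\chi)/\chi(y(s))$ is smooth.

Put $\Omega=V_3\cap F^{-1}(B)$. The set $y(B)=\{z\in\Omega:z=y(F(z))\}$ is closed in $\Omega$. By (4.4), every continuous function compactly supported in $\Omega\setminus y(B)$ has $\mu$-integral zero. Since $\mu$ has full support, $\Omega=y(B)$.

Thus $F:\Omega\to B$ is a homeomorphism. In this chart every element of $\mathcal A$ is smooth, and $\mu=J(s)\,ds$.

**The smooth structure.** The coordinates of each such chart lie in $\mathcal A$, so they are smooth in every other such chart. The charts therefore form a smooth atlas with $\mathcal A\subset C^\infty(X)$. Since $X$ is $\sigma$-compact, it is second countable.

Each element of $C_c^\infty(\Omega)$ is a cutoff times a smooth function of $F$, so it lies in $\mathcal A_c$. Partitions of unity give $\mathcal A_c=C_c^\infty(X)$. This equality also proves uniqueness of the smooth structure.

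By Lemma 3.1(b), the transition functions of $E$ and the components of elements of $H_\infty$ are smooth. So $E$ is smooth, and $C_c^\infty(X,E)\subset H_\infty\subset C^\infty(X,E)$.

**The operator.** At each point $z$, the map $a\mapsto c(a)(z)$ is a point derivation of $C_c^\infty(X)$. So $c(a)=\sum_j(\partial_ja)\,c(f_j)$ in the chart. Locality and the identity $D(a\zeta)=c(a)\zeta+aD\zeta$ show that $D$ is a first-order differential operator with smooth coefficients.

The covectors $df_j(x)$ form a basis of $T_x^*X$. The operators $c(f_j)(x)$ preserve $E'$, and
$$\Big(\sum_j\theta_jc(f_j)(x)\Big)^2=-|\theta|^2\quad\text{on }E'\qquad(\theta\in\mathbb R^m).$$
So $E'$ is a Clifford module for a Euclidean metric on $T^*_xX$. The minimal projection $\pi$ was arbitrary, and these projections sum to $1$. This gives the orthogonal decomposition of $E_x$, and ellipticity follows. ∎

## 7. Proofs of the corollaries

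Let $D$ be any self-adjoint extension of an elliptic first-order operator. Interior elliptic regularity and interpolation give continuous inclusions
$$H^t_{\rm comp}(X,E)\subset H_t\subset H^t_{\rm loc}(X,E)\qquad(t\ge0),\tag{7.1}$$
where the outer spaces are the usual Sobolev spaces.

**Proof of Corollary C.** If (1) holds, Lemma 3.2 shows that $g(a,a)$ commutes with all compactly supported smooth endomorphisms. So it is scalar, which gives (2). By Theorem A, (2) implies (3).

If (3) holds, $D^2$ has scalar principal symbol. For a compactly supported smooth endomorphism $T$, the operator $\operatorname{ad}_{D^2}^kT$ is then a compactly supported differential operator of order at most $k$. By (7.1), applied also to adjoints, $T\in\mathrm{OP}^0$. This gives (1).

For the converse, the same argument gives (R), and (O) is clear. For (F), use (7.1) and take $b=\chi^2$ and $\xi_j=\chi\zeta_j$, where $(\zeta_j)$ is a local orthonormal frame and $\chi$ a cutoff. ∎

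**Proof of Corollary D.** By (7.1) and the singular value estimates for Sobolev embeddings, the $k$-th singular value of $a\Lambda^{-t}$ is comparable to $k^{-t/n}$ for $0\ne a\in\mathcal A_c$ and $t>0$. So $(\mathcal A_c,H,D)$ is a finitely summable spectral triple of spectral dimension $n$.

By [CGRS, Proposition 3.21], it is smoothly summable provided
$$\Lambda^{-s/2-k}\operatorname{ad}_{D^2}^k(T)\,\Lambda^{-s/2}$$
is trace class for all $s>n$, $k\ge0$ and $T\in\mathcal A_c\cup[D,\mathcal A_c]$. Insert before the last factor a cutoff equal to $1$ near the support of $T$. This writes the operator as a product of two Hilbert–Schmidt operators. ∎

**Proof of Corollary B.** Theorem A gives $\mathcal A=C^\infty(X)$ with $X$ compact. Let $X'$ be a component, of dimension $n$. The singular value estimate above and condition 1 give $n\le p$. If $n<p$, then $1_{X'}\Lambda^{-p}$ is trace class. Condition 5 would then give $\mu(X')=0$, which is impossible. So $\dim X=p$.

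Associate to the cycle the smooth tensor $\omega=\sum a_0\,da_1\otimes\dots\otimes da_p$. For vector fields $V_1,\dots,V_p$, the number $\omega_x(V_1,\dots,V_p)$ is the pairing of the cycle with the Hochschild cochain
$$(a_0,\dots,a_p)\mapsto\big(a_0V_1(a_1)\cdots V_p(a_p)\big)(x).$$
If two consecutive fields equal $V$, this cochain is a coboundary, because derivations are cocycles and
$$aV^2(b)-V^2(ab)+V^2(a)b=-2V(a)V(b).$$
Hence $\omega$ is alternating.

The symbol of $D$ maps $\omega_x$ to the invertible matrix $\big(\sum a_0c(a_1)\cdots c(a_p)\big)(x)$. So $\omega$ vanishes nowhere. On a Clifford summand of $E_x$, a real $p$-form acts by an operator $T$ with $T^*=(-1)^{p(p+1)/2}T$, and $T\ne0$ if the form is nonzero. Since the image of $\omega$ is self-adjoint, $\omega$ is real or purely imaginary, according to $p$ alone. Thus it orients $X$. ∎

## 8. Each hypothesis is needed

**Without (O): a Cantor set.** Let $X=\{0,1\}^{\mathbb N}$ with the uniform product measure. Let $\mathbb E_n$ be conditional expectation on the first $n$ coordinates. On $L^2(X)$ put $D=\sum_{n\ge1}2^n(\mathbb E_n-\mathbb E_{n-1})$.

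On the range of $\mathbb E_n$ we have $\|\cdot\|_\infty\le2^{n/2}\|\cdot\|_2$. So $H_\infty$ is the algebra $\mathcal A$ of continuous functions with $\|a-\mathbb E_na\|_\infty=O(2^{-kn})$ for all $k$, and (F) holds. The function $a_n=(\mathbb E_n-\mathbb E_{n-1})a$ commutes with $\mathbb E_l$ for $l\ge n$. Hence $\|\operatorname{ad}_D^ka_n\|\le2^{k(n+1)}\|a_n\|_\infty$. Since $D=|D|$, summing over $n$ gives (R).

**Without (1.1): an interval.** Restrict $d+d^*$ on the circle to forms invariant under $\theta\mapsto-\theta$, and let $\mathcal A$ be the even smooth functions. Conditions (O) and (R) are inherited from the circle. The module $H_\infty=\mathcal A\oplus\mathcal A\sin\theta\,d\theta$ is free, and $(\xi|\eta)\in\mathcal A$. But $X=[0,\pi]$ has boundary, and (1.1) fails at its endpoints.

**Without (R): a pinched torus.** On the torus with coordinates $(t,\theta)$, put $w=\sin^{-2}(t/2)$, so that $|w'|\le w^{3/2}$. With Pauli matrices $\sigma_j$, let
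$$D=-i\sigma_1\partial_t-i\sigma_2w\,\partial_\theta\quad\text{on }L^2(\mathbb T^2,\mathbb C^2).$$
On $\theta$-independent sections use the periodic domain. On their orthogonal complement $H^\perp$ take the closure from smooth sections supported away from $t=0$.

On $H^\perp$ we have $\|wu\|\le\|w\partial_\theta u\|$. Integration by parts gives
$$\|Du\|^2\ge\|\partial_tu\|^2+\|w\partial_\theta u\|^2-\|w^{1/2}u\|\,\|w\partial_\theta u\|.$$
Since $\|w^{1/2}u\|^2\le\|u\|\|wu\|$, it follows that $\|w\partial_\theta u\|\le C(\|Du\|+\|u\|)$.

For $u\in H^\perp$ in the maximal domain, put $\rho=w^k(1+\varepsilon w)^{-k-1}$. Then $|\rho'|\le(2k+1)w^{1/2}\rho$, and cutting off near $t=0$ shows that $\rho u$ is in the minimal domain. Apply the estimate to $\rho u$, absorb the $\rho'$ term, and let $\varepsilon\to0$. This gives
$$\|w^{k+1}u\|\le\|w^{k+1}\partial_\theta u\|\le C_k\big(\|w^kDu\|+\|w^ku\|\big).$$
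The case $k=0$ allows the same cutoff for $u$ itself, so $D$ is self-adjoint.

By induction, $w^k\partial_\theta^ju\in L^2$ for all $j,k$ when $u\in H_\infty\cap H^\perp$. Solving for $\partial_tu$ in terms of $Du$ gives the same for all $t$-derivatives. So $H_\infty\cap H^\perp$ consists exactly of the smooth sections in $H^\perp$ that are flat along $t=0$.

Hence $H_\infty=\mathcal A^2$, where $\mathcal A$ is spanned by the smooth functions of $t$ and the smooth functions flat along $t=0$. Conditions (O) and (F) hold. But $X$ is the torus with the circle $t=0$ collapsed to a point, which is not a manifold.
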